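\documentclass[oneside,a4paper,12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem*{Not}{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Dom}{\mathsf D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\bG}{\mathbf G}
\newcommand{\cE}{\mathcal E}
\numberwithin{equation}{section}

\begin{document}
\title[The Kato Square Root Estimate]{Sharp Dimensional Growth and Failure of the Kato Square Root Estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the best constant in the Kato square root estimate on $\R^n$, for coefficients with $|A|\le1$ and $\re A\ge\cos\omega$, is $n^{\omega/\pi}$ up to a power of $\log n$. We also show that the square root property fails for the Neumann problem on a bounded domain in $\R^3$, and on a complete surface whose balls have Euclidean volume growth. In both cases the coefficient is smooth, scalar and arbitrarily close to $1$. In particular, volume doubling does not imply the $L^2$ functional calculus on which the local Hardy spaces of Carbonaro, McIntosh and Morris are built.
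\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

Let $L=-\dv A\nabla$ be a uniformly elliptic operator with bounded complex coefficients. The square root problem, which goes back to Kato \cite{Kato} and Lions \cite{Lions}, asks whether the domain of $\sqrt L$ is the form domain $W^{1,2}$. On $\R^n$ it was solved by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian \cite{AHLMT}. In the first order approach of \cite{AKMc}, it follows from the boundedness of the holomorphic functional calculus of a perturbed Dirac operator.

That calculus is the starting point for Hardy spaces of differential forms. Extending the work of Auscher, McIntosh and Russ \cite{AMcR}, Carbonaro, McIntosh and Morris \cite{CMcM} construct local Hardy spaces on complete manifolds that are exponentially locally doubling. Their operator $\mathcal D$ must satisfy resolvent bounds (H1) and a commutator bound (H3). It must also have a bounded functional calculus in $L^2$ on the union of a bisector and a disc, which is hypothesis (H2). For perturbed Dirac operators, (H1) and (H3) are elementary, whereas (H2) contains a Kato estimate. One would like to know how much geometry (H2) requires.

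For the unperturbed Riesz transform on functions, the corresponding question has recently been answered. Its weak type $(1,1)$ bound does not depend on the dimension \cite{OSS}, and it holds on every complete noncompact manifold \cite{CJLL}. We show that neither statement has an analogue for the Kato estimate, and we find the exact rate at which the first one breaks down.

\begin{Def}
Given $\omega\in(0,\pi/2)$, let $\mathscr A_n(\omega)$ be the set of measurable functions $A:\R^n\to\C^{n\times n}$ such that
\[
|A(x)\xi|\le|\xi|\quad\text{and}\quad \re\langle A(x)\xi,\xi\rangle\ge\cos\omega\,|\xi|^2
\]
for all $x\in\R^n$ and $\xi\in\C^n$. The \emph{Kato constant} $K_n(\omega)$ is the least $K$ such that $\|\sqrt Lu\|_2\le K\|\nabla u\|_2$ for all $A\in\mathscr A_n(\omega)$ and $u\in W^{1,2}(\R^n)$.
\end{Def}

Every uniformly elliptic matrix is a positive multiple of one in some $\mathscr A_n(\omega)$. Applying the definition to $A^*$ gives the reverse inequality, with constant $K_n(\omega)/\cos\omega$. Our principal result determines the growth of $K_n(\omega)$.

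\begin{Thm}\label{T:dim}
There is an absolute constant $c$, and for each $\omega\in(0,\pi/2)$ a constant $C_\omega$, such that
\[
C_\omega^{-1}\,n^{\omega/\pi}\le K_n(\omega)\le C_\omega\, n^{\omega/\pi}(\log 2n)^c
\]
for all $n\ge1$.
\end{Thm}

The examples behind the lower bound can be folded into a space of fixed dimension. Below, $L=-\dv a\nabla$ is the operator associated with the form $\int a\nabla u\cdot\overline{\nabla v}$ on $W^{1,2}$. On an open set, this means Neumann boundary conditions.

\begin{Thm}\label{T:fail}
For each $\epsilon>0$, each of the following spaces can be chosen, together with a smooth scalar function $a$ on it satisfying $|a-1|\le\epsilon$:
\begin{enumerate}
\item A bounded connected open set $\Omega\subset\R^3$ such that $W^{1,2}(\Omega)\not\subseteq\Dom(\sqrt L)$;
\item A complete Riemannian surface $M$, with $V(x,r)\eqsim r^2$ for all $x\in M$ and $r>0$, such that $W^{1,2}(M)\not\subseteq\Dom(\sqrt L)$;
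\item A complete Riemannian surface with bounded curvature and positive injectivity radius on which no estimate $\|\sqrt Lu\|_2\le C\|\nabla u\|_2$ holds.
\end{enumerate}
\end{Thm}

This has the following consequence for the framework of \cite{CMcM}.

\begin{Cor}\label{C:H2}
On some doubling complete surface there is an operator $\mathcal D$ that satisfies (H1) and (H3), but for which the local Riesz transform $\mathcal D(\mathcal D^2+bI)^{-1/2}$ is unbounded on $L^2$ for every $b>0$. Thus (H2) fails for every choice of the disc.
\end{Cor}

The square root property is known on Lipschitz domains \cite{AKMc2} and on locally uniform domains \cite{BEH}. On manifolds, it is known for submanifolds with bounded second fundamental form \cite{Morris}, under bounds on the Ricci curvature and the injectivity radius \cite{BMc}, and for certain cylindrical geometries \cite{BR}. Parts (1) and (2) of Theorem~\ref{T:fail} show that geometric hypotheses cannot be dispensed with. On the surface in (3) we have $\Dom(\sqrt L)=W^{1,2}$ by \cite{BMc}, so the restriction to inhomogeneous estimates, there and in the local theory of \cite{CMcM}, is necessary.

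Counterexamples for abstract forms are due to Lions \cite{Lions} and McIntosh \cite{Mc72}. The latter is based on the unboundedness of triangular truncation, and our matrices are a quantitative form of it. The closest earlier result is that of Maas and van Neerven \cite{MvN}. They reduce the square root problem for certain operators on Wiener space to an abstract one, so that it can fail in infinite dimensions. We know of no earlier counterexample among scalar second order elliptic operators in divergence form in finite dimensions. We also know of no earlier polynomial bound for $K_n(\omega)$. The proof in \cite{AHLMT} sums over a covering of $\C^n$ by exponentially many cones.

Our upper bound therefore comes from a different proof of the Kato estimate, which uses neither a $T(b)$ theorem nor a sectorial decomposition. It attaches a homogenised matrix to each dyadic cube, and obtains a Carleson estimate from the monotonicity of a $2n\times2n$ Gram matrix. Such subadditive quantities, and their use together with Caccioppoli's inequality, are borrowed from the quantitative homogenisation theory of Armstrong, Kuusi and Mourrat \cite{AKM,AK}. The random grids come from \cite{NTV,Hyt}, and the approximation of networks by manifolds follows Colin de Verdi\`ere \cite{CdV}.

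We do not decide whether the logarithm in Theorem~\ref{T:dim} is needed, nor whether Theorem~\ref{T:fail}(1) holds in $\R^2$.

We write $\|\cdot\|$ for Hilbert space norms and operator norms, and $C,c$ for positive constants that may change from line to line. The volume of a geodesic ball is $V(x,r)$, and $x\eqsim y$ means $C^{-1}x\le y\le Cx$.

Section~\ref{S:quad} replaces square roots by square functions. Section~\ref{S:proj} introduces the projections that are used in Section~\ref{S:main} to prove a bound of order $\sqrt n\log 2n$. Theorem~\ref{T:dim} is proved in Section~\ref{S:sharp}, and Theorem~\ref{T:fail} and Corollary~\ref{C:H2} in Section~\ref{S:fail}.

\section{Quadratic Estimates}\label{S:quad}

Let $\fa$ be a closed densely defined form on a complex Hilbert space, with $|\im\fa(u,u)|\le C\re\fa(u,u)$. Put $\fh(u)=\re\fa(u,u)$. The associated operator $L$ is maximal accretive, and $\Dom(L)$ is dense in $\Dom(\fa)$. Define
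\[
S_L(u)=\Big(\int_0^\infty\|u-(I+t^2L)^{-1}u\|^2\,\frac{dt}{t^3}\Big)^{1/2},
\qquad
\varkappa(L)=\sup_{\fh(u)>0}\frac{S_L(u)}{\fh(u)^{1/2}} .
\]
We have $S_{sL}=\sqrt s\,S_L$ for $s>0$. The number $\varkappa(L)$ does not change when the form or the inner product is multiplied by a positive constant. If $L$ is self-adjoint, then $S_L(u)^2=\fh(u)/2$ by the spectral theorem.

We use the following case of McIntosh's theorem on quadratic estimates \cite{Mc86,ADMc}. The constant is absolute because a maximal accretive operator has a contractive $H^\infty$ functional calculus on the right half-plane.

\begin{Lem}\label{L:Mc}
There is an absolute constant $C$ such that $C^{-1}\|\sqrt Lu\|\le S_L(u)\le C\|\sqrt Lu\|$ for all $u\in\Dom(\sqrt L)$.
\end{Lem}

Lower bounds will be transported from matrices to differential operators by the next lemma.

\begin{Lem}\label{L:transfer}
Let $B$ be the operator of such a form on a finite dimensional Hilbert space $H_0$, and let $0<k<\varkappa(B)$. There exist $f_0\in H_0$ and $\epsilon,C>0$, depending only on $B$ and $k$, with the following property. Suppose that $\iota:H_0\to\Dom(\fa)$ is linear, and that
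\begin{equation}\label{E:quasi}
\big|\|\iota f\|-\|f\|\big|\le\epsilon\|f\|,\qquad
|\fa(\iota f,\varphi)-\langle\iota Bf,\varphi\rangle|\le\epsilon\|f\|\big(\|\varphi\|^2+\fh(\varphi)\big)^{1/2}
\end{equation}
for all $f\in H_0$ and $\varphi\in\Dom(\fa)$. Then $u=\iota f_0$ satisfies $S_L(u)\ge k\,\fh(u)^{1/2}$ and $0<\|u\|^2\le C\fh(u)$.
\end{Lem}

\begin{proof}
Choose $f_0$ and $T>1$ so that, with $f_t=(I+t^2B)^{-1}f_0$,
\[
\int_{1/T}^T\|f_0-f_t\|^2\,\frac{dt}{t^3}>k^2\re\langle Bf_0,f_0\rangle>0 .
\]
The vector $w=(I+t^2L)^{-1}u-\iota f_t$ satisfies
\[
\langle w,\varphi\rangle+t^2\fa(w,\varphi)=t^2\big(\langle\iota Bf_t,\varphi\rangle-\fa(\iota f_t,\varphi)\big).
\]
Taking $\varphi=w$ gives $\|w\|=O(\epsilon)$ uniformly for $t\in[1/T,T]$. Hence $\|u-(I+t^2L)^{-1}u\|=\|f_0-f_t\|+O(\epsilon)$ there. Taking $\varphi=u$ in \eqref{E:quasi}, and polarising the first condition, gives $\fh(u)=\re\langle Bf_0,f_0\rangle+O(\epsilon)$. Both conclusions follow when $\epsilon$ is small.
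\end{proof}

\section{Local Harmonic Projections}\label{S:proj}

In this section and the next, $A\in\mathscr A_n(\omega)$ and $\lambda=\cos\omega$. It is essential to keep track of constants.

\begin{Not}
Here $x\lesssim y$ means that $x\le C\lambda^{-c}y$ with $C$ and $c$ absolute. Let $\sQ=\bigcup_{k\in\Z}\sQ_k$ be any translate of the standard dyadic grid, where the cubes of $\sQ_k$ have side $2^k$. Let $E_k$ be the operator that averages over the cubes of $\sQ_k$. Let $\Lambda_t$ be the Fourier multiplier with symbol $\min\{1,t|\xi|\}$. The Hilbert--Schmidt norm of a matrix is $|\cdot|_2$.
\end{Not}

For $G\in L^2(\R^n;\C^n)$, define $\Theta_tG=-t(I+t^2L)^{-1}\dv G$ by the Lax--Milgram lemma. Testing the equation with its solution gives $\|\Theta_tG\|\lesssim\|G\|$. We also have $\|\Theta_tG\|\le t\|\dv G\|$. Splitting $G$ at the frequency $1/t$, we obtain
\begin{equation}\label{E:theta1}
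\|\Theta_tG\|\lesssim\|\Lambda_tG\|\le\|G\| .
\end{equation}
For $\phi\in W^{1,2}(\R^n)$ we have
\begin{equation}\label{E:theta2}
\Theta_tA\nabla\phi=t^{-1}\big(\phi-(I+t^2L)^{-1}\phi\big),\qquad\text{so}\qquad\|\Theta_tA\nabla\phi\|\le2t^{-1}\|\phi\| .
\end{equation}

\begin{Lem}\label{L:step}
We have $\|g-E_kg\|\le2^k\|\nabla g\|$ for $g\in W^{1,2}$, and
\[
\|E_k\Lambda_t\|=\|\Lambda_tE_k\|\le C(nt2^{-k})^{1/2}
\]
with $C$ absolute.
\end{Lem}

\begin{proof}
The first Neumann eigenvalue of the unit cube is $\pi^2$ in every dimension, which gives the first bound. If $g=E_kg$, then $\|g(\cdot+se_i)-g\|^2\le4s2^{-k}\|g\|^2$ for $s>0$. The second bound now follows from Plancherel's theorem and
\[
\min\{1,t|\xi|\}^2\le\sum_{l=1}^n\min\{1,t|\xi_l|\}^2\le C\sum_{l=1}^n\frac1t\int_0^t|e^{is\xi_l}-1|^2\,ds .\qedhere
\]
\end{proof}

\begin{Def}
For a cube $Q$, let $\mathcal H_Q$ be the closed subspace of $L^2(Q;\C^n)$ consisting of all $\nabla v$ such that $v\in W^{1,2}(Q)$ and
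\[
\langle\nabla v,A\nabla\phi\rangle=0\quad\text{for all }\phi\in W^{1,2}_0(Q).
\]
Let $\Pi_k$ be the operator that acts on each $Q\in\sQ_k$ as the orthogonal projection onto $\mathcal H_Q$. It acts on matrix functions column by column.
\end{Def}

A solution on a cube restricts to a solution on each subcube. Therefore $\Pi_k\Pi_{k+1}=\Pi_{k+1}\Pi_k=\Pi_{k+1}$, and the differences $\Pi_k-\Pi_{k+1}$ are mutually orthogonal projections.

\begin{Lem}\label{L:proj}
The following hold:
\begin{enumerate}
\item If $G\in L^2$ and $\Pi_kG=0$, then $\|\Theta_tG\|\lesssim2^kt^{-1}\|G\|$;
\item If $Q\in\sQ_k$ and $\xi\in\C^n$, then $\|\Pi_k\xi\|_{L^2(Q)}\ge\lambda\|\xi\|_{L^2(Q)}$.
\end{enumerate}
\end{Lem}

\begin{proof}
To prove (1), on each $Q\in\sQ_k$ choose $\phi\in W^{1,2}_0(Q)$ so that $\sigma=G-A\nabla\phi$ is orthogonal to $\nabla W^{1,2}_0(Q)$. The field $\sigma$ is also orthogonal to $\mathcal H_Q$. Solving the Dirichlet problem for $A^*$ shows that $\nabla W^{1,2}(Q)=\mathcal H_Q+\nabla W^{1,2}_0(Q)$. Piecing the cubes together, we obtain $G=A\nabla\phi+\sigma$ on $\R^n$, where $\dv\sigma=0$, $\phi\in W^{1,2}(\R^n)$ and $\|\phi\|\le2^k\|\nabla\phi\|\le2^k\lambda^{-1}\|G\|$. Now apply \eqref{E:theta2}.

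To prove (2), choose $\nabla v\in\mathcal H_Q$ with $v-x\cdot\xi\in W^{1,2}_0(Q)$. In $L^2(Q)$ we have $\lambda\|\nabla v\|^2\le|\langle\nabla v,A\xi\rangle|$, so $\|\nabla v\|\le\lambda^{-1}\|\xi\|$. The mean of $\nabla v$ is $\xi$. Hence $\|\xi\|^2=\langle\Pi_k\xi,\nabla v\rangle\le\lambda^{-1}\|\Pi_k\xi\|\|\xi\|$.
\end{proof}

Consider the $n\times2n$ matrix function $\bG=(A\ \ I)$, and define
\[
\bG_k=\Pi_k\bG,\qquad\Gamma_k=\bG_k-\bG_{k+1},\qquad J_k=E_k(\bG_k^*\bG_k).
\]
If $X:\R^n\to\C^{2n}$ is constant on the cubes of $\sQ_k$, then $\bG_kX=\Pi_k(\bG X)$. In particular, $0\le J_k\le2I$. The factor $\sqrt n$ in our estimates originates in the following proposition.

\begin{Prop}\label{P:Carleson}
Let $\nu_k=|\Gamma_k|_2^2+|J_k-J_{k+1}|_2^2$. For each integer $i\ge1$ and each $F\in L^2(\R^n;\C^n)$, we have
\[
\sum_{k\in\Z}\int\nu_k\,|E_{k+i}F|^2\le40\,n\,\|F\|^2 .
\]
\end{Prop}

\begin{proof}
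Let $Q_0\in\sQ_j$. Orthogonality in $L^2(Q_0)$ gives
\[
\sum_{k<j}\int_{Q_0}|\Gamma_k|_2^2\le\int_{Q_0}|\bG|_2^2\le2n|Q_0| .
\]
It also gives $E_{k+1}J_k-J_{k+1}=E_{k+1}(\Gamma_k^*\Gamma_k)\ge0$. The trace of a product of two nonnegative matrices is nonnegative. Thus, for $k<j$,
\begin{align*}
\int_{Q_0}|J_k-J_{k+1}|_2^2
&=\int_{Q_0}\Big(|J_k|_2^2-|J_{k+1}|_2^2-2\operatorname{tr}\big(J_{k+1}(E_{k+1}J_k-J_{k+1})\big)\Big)\\
&\le\int_{Q_0}\big(|J_k|_2^2-|J_{k+1}|_2^2\big).
\end{align*}
The right side telescopes, and $|J_k|_2^2\le8n$. Hence $\sum_{k<j}\int_{Q_0}\nu_k\le10n|Q_0|$.

Now put $\beta_Q=\int_Q\nu_k$ for $Q\in\sQ_{k+i}$. Then $\sum_{Q\subseteq Q_0}\beta_Q\le10n|Q_0|$ for every $Q_0\in\sQ$. The result follows from the dyadic Carleson embedding theorem, whose constant is $4$ in every dimension by Doob's inequality.
\end{proof}

We shall also need to recover an element of $\mathcal H_Q$, away from $\partial Q$, from its averages over small cubes. Let $m$ be the least integer such that $2^{m/2}\ge340\,n^{3/2}/\lambda$. Then $m\lesssim\log2n$. For a cube $Q$ of side $\ell$, put
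\[
Q'=\{x\in Q:\operatorname{dist}(x,\partial Q)\ge\ell/(8n)\}.
\]

\begin{Lem}\label{L:interior}
If $Q\in\sQ_{k+m}$ and $r\in\mathcal H_Q$, then
\[
\|r\|_{L^2(Q')}\le\lambda^{-1}\|E_kr\|_{L^2(Q)}+\tfrac1{10}\|r\|_{L^2(Q)} .
\]
\end{Lem}

\begin{proof}
Write $r=\nabla v$ on $Q$, and extend $r$ by zero. Let $\ell=2^{k+m}$ and $\rho=2^{k+m/2}$. Choose $0\le\chi\le1$ equal to $1$ on $Q'$, vanishing within distance $\ell/(16n)$ of $\partial Q$, and with $|\nabla\chi|\le16n/\ell$.

Let $\eta$ be the normalised indicator function of the cube of side $\rho$ centred at the origin. Since $\rho<\ell/(8n)$, the function $\eta*v$ is defined near the support of $\chi$, and the $L^2$ norm of $v-\eta*v$ on that support is at most $\sqrt n\rho\|r\|$. Testing the equation for $v$ with $\chi^2(v-\eta*v)$ gives
\[
\lambda\|\chi r\|\le\|\eta*r\|+32\,n^{3/2}\rho\,\ell^{-1}\|r\| .
\]
Each $\partial_j\eta$ is a measure of total variation $2/\rho$. By Lemma~\ref{L:step}, the operator $g\mapsto(I-E_k)(\eta*g)$ has norm at most $2^{k+1}\sqrt n/\rho$, and so does its adjoint. Thus
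\[
\|\eta*r\|\le\|E_kr\|+2^{k+1}\sqrt n\,\rho^{-1}\|r\| .
\]
Altogether $\lambda\|\chi r\|\le\|E_kr\|+34\,n^{3/2}2^{-m/2}\|r\|$, and the result follows from the choice of $m$.
\end{proof}

\section{The Main Estimate}\label{S:main}

We now prove the Kato estimate with a constant whose power of $n$ is optimal as $\omega$ tends to $\pi/2$.

\begin{Thm}\label{T:main}
There are absolute constants $C$ and $c$ such that
\[
S_L(u)\le C(\cos\omega)^{-c}\sqrt n\,\log(2n)\,\|\nabla u\|
\]
for all $A\in\mathscr A_n(\omega)$ and $u\in W^{1,2}(\R^n)$.
\end{Thm}

Let $F=\nabla u$ and $F_k=E_kF$. The matrices $W_k=E_k\Pi_kA$ and $P_k=E_k\Pi_kI$ are the two lower $n\times n$ blocks of $J_k$. Lemma~\ref{L:proj}(2) shows that $P_k\ge\lambda^2I$. We may therefore define the homogenised matrix $M_k=P_k^{-1}W_k$, and set
\[
q_k=M_kF_k,\qquad X_k=(F_k,-q_k),\qquad r_k=\bG_kX_k=\Pi_k(AF_k-q_k).
\]
The choice of $M_k$ ensures that
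\begin{equation}\label{E:mean}
E_kr_k=0 .
\end{equation}
In operator norm we have $|M_k|\lesssim1$. The identity
\[
M_k-M_{k+1}=P_k^{-1}(W_k-W_{k+1})-P_k^{-1}(P_k-P_{k+1})M_{k+1}
\]
shows that $|M_k-M_{k+1}|\lesssim\nu_k^{1/2}$.

\begin{Lem}\label{L:incr}
For every grid and every $i\ge1$, we have
\[
\sum_{k\in\Z}\big(\|\Gamma_{k-i}X_k\|^2+\|q_k-q_{k+1}\|^2+\|r_k-r_{k+1}\|^2\big)\lesssim n\|F\|^2 .
\]
\end{Lem}

\begin{proof}
Since $|X_k|\lesssim|F_k|$, the first term is controlled by Proposition~\ref{P:Carleson}. Next,
\[
|X_k-X_{k+1}|\lesssim|F_k-F_{k+1}|+\nu_k^{1/2}|F_{k+1}| .
\]
The same proposition and the orthogonality of martingale differences give $\sum_k\|X_k-X_{k+1}\|^2\lesssim n\|F\|^2$. This controls the second term. The third is controlled by the identity
\[
r_k-r_{k+1}=\Pi_k\big(\bG(X_k-X_{k+1})\big)+\Gamma_kX_{k+1}.\qedhere
\]
\end{proof}

To estimate $r_k$ itself, we average over grids. Fix a positive integer $N$. Translate the standard grid by a point $y$ chosen uniformly from the finite set $2^{-N}\Z^n\cap[0,2^{N+m})^n$, and write $\mathbb E$ for the expectation.

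\begin{Lem}\label{L:resid}
We have $\mathbb E\sum_{|k|\le N}\|r_k\|^2\lesssim n(\log2n)^2\|F\|^2$.
\end{Lem}

\begin{proof}
Let $|k|\le N$, $d_k=r_k-r_{k+m}$ and $Y=\bigcup_{Q\in\sQ_{k+m}}Q'$. The restriction of $r_{k+m}$ to each $Q\in\sQ_{k+m}$ belongs to $\mathcal H_Q$. By \eqref{E:mean}, we have $E_kr_{k+m}=-E_kd_k$. Lemma~\ref{L:interior} then gives
\[
\|r_k\|_{L^2(Y)}\le\|d_k\|+\lambda^{-1}\|d_k\|+\tfrac1{10}\|r_{k+m}\|\le3\lambda^{-1}\|d_k\|+\tfrac1{10}\|r_k\| .
\]

The function $r_k$ depends only on the partition $\sQ_k$, that is, on $y$ modulo $2^k\Z^n$. Given this partition, each of its cubes is equally likely to occupy any of the $2^{mn}$ positions in its ancestor in $\sQ_{k+m}$. The probability that it is not contained in $Y$ is at most $2n(\frac1{8n}+2^{-m})\le\frac12$. Therefore
\[
\tfrac12\mathbb E\|r_k\|^2\le\mathbb E\|r_k\|^2_{L^2(Y)}\le18\lambda^{-2}\,\mathbb E\|d_k\|^2+\tfrac1{50}\mathbb E\|r_k\|^2 .
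\]
All these quantities are finite, so $\mathbb E\|r_k\|^2\lesssim\mathbb E\|d_k\|^2$. Finally, $\sum_k\|d_k\|^2\le m^2\sum_k\|r_k-r_{k+1}\|^2$, and we apply Lemma~\ref{L:incr}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By \eqref{E:theta2}, we have $S_L(u)^2=\int_0^\infty\|\Theta_tAF\|^2\,dt/t$. For $2^k\le t<2^{k+1}$, we apply $\Theta_t$ to each term in the decomposition
\[
AF=A(F-F_k)+(I-\Pi_k)(\bG X_k)+q_k+r_k .
\]

For the first term, let $F^{(j)}=\nabla u^{(j)}$ be the part of $F$ with frequencies $2^{-j}\le|\xi|<2^{1-j}$. If $j>k$, then Lemma~\ref{L:step} gives
\[
\|F^{(j)}-E_kF^{(j)}\|\le2^{k-j+1}\|F^{(j)}\| .
\]
If $j\le k$, then $\|\Theta_tAF^{(j)}\|\le2^{j-k+1}\|F^{(j)}\|$ by \eqref{E:theta2}. Since $F^{(j)}=\Lambda_{2^j}F^{(j)}$, Lemma~\ref{L:step} also gives $\|E_kF^{(j)}\|\lesssim(n2^{j-k})^{1/2}\|F^{(j)}\|$. Hence
\begin{equation}\label{E:I}
\|\Theta_tA(F-F_k)\|\lesssim\sqrt n\sum_{j\in\Z}2^{-|j-k|/2}\|F^{(j)}\| .
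\end{equation}

For the second term and any $l\ge1$, write
\[
(I-\Pi_k)(\bG X_k)=\sum_{i=1}^l\Gamma_{k-i}X_k+(I-\Pi_{k-l})(\bG X_k).
\]
The field $\Gamma_{k-i}X_k$ is annihilated by $\Pi_{k-i+1}$, and the remainder by $\Pi_{k-l}$. Applying Lemma~\ref{L:proj}(1) and letting $l\to\infty$, we obtain
\begin{equation}\label{E:II}
\|\Theta_t(I-\Pi_k)(\bG X_k)\|\lesssim\sum_{i\ge1}2^{-i}\|\Gamma_{k-i}X_k\| .
\end{equation}

For the third term, note that $\|q_j\|\lesssim\|F_j\|\to0$ as $j\to\infty$. Thus $q_k=\sum_{j\ge k}(q_j-q_{j+1})$, where the summand with index $j$ is constant on the cubes of $\sQ_j$. By \eqref{E:theta1} and Lemma~\ref{L:step},
\begin{equation}\label{E:III}
\|\Theta_tq_k\|\lesssim\sum_{i\ge0}\min\{1,(n2^{-i})^{1/2}\}\,\|q_{k+i}-q_{k+i+1}\| .
\end{equation}
The coefficients in this sum add up to at most $C\log2n$.

By Minkowski's inequality and Lemma~\ref{L:incr}, the right sides of \eqref{E:I}, \eqref{E:II} and \eqref{E:III} have $\ell^2$ norm in $k$ that is $\lesssim\sqrt n\log(2n)\|F\|$. Since $\|\Theta_tr_k\|\lesssim\|r_k\|$, we conclude that
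\[
\int_{2^{-N}}^{2^{N+1}}\|\Theta_tAF\|^2\,\frac{dt}t\lesssim n(\log2n)^2\|F\|^2+\sum_{|k|\le N}\|r_k\|^2
\]
for every grid. The left side does not depend on the grid. Take expectations, apply Lemma~\ref{L:resid}, and let $N\to\infty$.
\end{proof}

\section{The Sharp Exponent}\label{S:sharp}

We return to writing constants explicitly, and put $\lambda=\cos\omega$ as before.

\subsection{The Upper Bound}
The exponent $\omega/\pi$ is obtained by interpolating between Theorem~\ref{T:main} and the self-adjoint case. The numerical range of $A\in\mathscr A_n(\omega)$ lies in the sector $|\arg z|\le\omega$. The Hermitian matrices
\[
B_\pm=\frac12\Big(\frac{\re A}{\cos\omega}\pm\frac{\im A}{\sin\omega}\Big)
\]
are therefore nonnegative, and
\begin{equation}\label{E:split}
A=e^{i\omega}B_++e^{-i\omega}B_-,\qquad I\le B_++B_-\le\lambda^{-1}I .
\end{equation}
For $\zeta=s+i\theta$ with $|\theta|<\pi/2$, put $A_\zeta=e^\zeta B_++e^{-\zeta}B_-$ and $L_\zeta=-\dv A_\zeta\nabla$. Then
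\[
|A_\zeta|\le\lambda^{-1}e^{|s|}\quad\text{and}\quad\re A_\zeta\ge e^{-|s|}\cos\theta\,I .
\]

Fix $u\in W^{1,2}$ with $\|\nabla u\|=1$, and fix $T>1$. The function
\[
\Phi(\zeta)=e^{-\zeta^2}\big(u-(I+t^2L_\zeta)^{-1}u\big)_{t\in[1/T,T]}
\]
is bounded and holomorphic on the strip $|\im\zeta|<\pi/2$, with values in $L^2([1/T,T],t^{-3}dt;L^2)$. For real $\zeta$ the operator $L_\zeta$ is self-adjoint, so $\|\Phi(\zeta)\|\le C_\omega$. For $0<\theta<\pi/2$, Theorem~\ref{T:main} applied to $\lambda e^{-|s|}A_\zeta$ gives
\[
\|\Phi(s+i\theta)\|\le C_\omega e^{-s^2+c|s|}(\cos\theta)^{-c}\sqrt n\log2n .
\]
Choose $\theta=\pi/2-(\pi/2-\omega)/(2\log4n)$. Then $\theta>\omega$, $(\cos\theta)^{-1}\le C_\omega\log2n$ and $n^{\omega/(2\theta)}\le Cn^{\omega/\pi}$. The three lines theorem yields
\[
\|\Phi(i\omega)\|\le C_\omega n^{\omega/\pi}(\log2n)^{c}.
\]
Letting $T\to\infty$ gives the same bound for $S_L(u)$. By Lemma~\ref{L:Mc}, the upper estimate in Theorem~\ref{T:dim} holds on $\Dom(L)$. It extends to $W^{1,2}$ because $\Dom(L)$ is dense there and $\sqrt L$ is closed.

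\subsection{The Lower Bound}
Let $\alpha=\omega/\pi$, and consider the Cauchy matrix
\[
A_0=\Big(\frac{\sin\omega}{\pi(k-j+\alpha)}\Big)_{j,k=1}^n,
\]
in which $j$ is the row index. Its entries are Fourier coefficients of the function $e^{i\alpha(\vartheta-\pi)}$ on $(0,2\pi)$. So $A_0$ is a compression of multiplication by a unimodular function with argument in $[-\omega,\omega]$. Hence $|A_0|\le1$ and $\re A_0\ge\lambda I$.

\begin{Lem}\label{L:matrix}
Let $n\ge8$, $\cE=\operatorname{diag}(\tau^{-1},\dots,\tau^{-n})$ and $B=\cE A_0\cE$. If $\tau$ is large enough, then $\varkappa(B)\ge C_\omega^{-1}n^\alpha$.
\end{Lem}

\begin{proof}
For $1\le j\le n$, define
\[
\rho_j(s)=\frac1{s-j+\alpha}\prod_{i<j}\frac{(s-i)(j-i)}{(s-i+\alpha)(j-i-\alpha)}=\sum_{i\le j}\frac{\eta_{ji}}{s-i+\alpha}.
\]
The residue at $j-\alpha$ is $\eta_{jj}=1$, and $\rho_j$ vanishes at $1,\dots,j-1$. The matrix with entries $U_{jk}=\pi^{-1}\sin\omega\,\rho_j(k)$ is therefore upper triangular, and
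\begin{equation}\label{E:LU}
\sum_{i\le j}\eta_{ji}(A_0p)_i=(Up)_j\qquad\text{for all }p\in\C^n .
\end{equation}
Euler's product for the sine shows that $0<U_{jj}\le1$.

Suppose that $n/4\le j\le n/2$ and $k\ge3n/4$. Then
\[
\prod_{i<j}\frac{k-i}{k-i+\alpha}\ge\Big(1+\frac{4\alpha}n\Big)^{-n/2}\ge e^{-1}
\quad\text{and}\quad
\prod_{i<j}\frac{j-i}{j-i-\alpha}\ge j^\alpha,
\]
so $U_{jk}\ge C_\omega^{-1}n^{\alpha-1}$. If $\xi$ is the indicator vector of $\{k\ge3n/4\}$, it follows that $|U\xi|\ge C_\omega^{-1}n^\alpha|\xi|$.

Let $u=\cE^{-1}\xi$, so that $\re\langle Bu,u\rangle\le|\xi|^2$. Put
\[
y=t^{-1}\big(u-(I+t^2B)^{-1}u\big),\qquad p=t\cE y,\qquad x=(t\cE)^{-1}y .
\]
Then $x=A_0(\xi-p)$. Pairing with $p$ gives $|y|^2+\langle A_0p,p\rangle=\langle A_0\xi,p\rangle$, so $y$ is bounded uniformly in $t$ and $\tau$.

Take $t=s\tau^j$ with $1\le s\le2$, and let $\tau\to\infty$. Then $x_i\to0$ for $i<j$ and $p_k\to0$ for $k>j$, uniformly in $s$. Also $x_j=y_j/s$ and $p_j=sy_j$. Hence \eqref{E:LU} gives
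\[
(s^{-1}+sU_{jj})\,y_j=(U\xi)_j+o(1),
\]
so $|y|\ge|(U\xi)_j|/3-o(1)$. The intervals $[\tau^j,2\tau^j]$ are disjoint when $\tau>2$, and $S_B(u)^2=\int_0^\infty|y|^2\,dt/t$. We conclude that
\[
\liminf_{\tau\to\infty}S_B(u)^2\ge\tfrac19\log2\;|U\xi|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{T:dim}]
Taking $A=I$ shows that $K_n(\omega)\ge1$, so we may assume that $n\ge8$. Fix $\tau$ and $B$ as in Lemma~\ref{L:matrix}, and define
\[
Z(x)=\operatorname{diag}\big(e^{i\tau^{-j}x_j}\big)_{j=1}^n,\qquad A(x)=Z(x)A_0Z(x)^* .
\]
Then $A\in\mathscr A_n(\omega)$, and $A$ is smooth with bounded derivatives.

For $f\in\C^n$, let $p_f(x)=\sum_jf_je^{i\tau^{-j}x_j}$. We have $\nabla p_f=iZ\cE f$ and $A\nabla p_f=iZA_0\cE f$, whence
\[
-\dv A\nabla p_f=p_{Bf}.
\]
Choose $\chi\in C_c^\infty(\R^n)$ with $\|\chi\|=1$, and put $\iota f=R^{-n/2}\chi(\cdot/R)\,p_f$. As $R\to\infty$, we have $\|\iota f\|\to|f|$ and $\|L\iota f-\iota Bf\|\to0$. Thus \eqref{E:quasi} holds for large $R$. Lemma~\ref{L:transfer} provides a nonzero $u\in W^{1,2}$ with $S_L(u)\ge\frac12\varkappa(B)\lambda^{1/2}\|\nabla u\|$, and Lemma~\ref{L:Mc} completes the proof.
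\end{proof}

\section{Counterexamples on Domains and Manifolds}\label{S:fail}

Fix $\omega\in(0,\pi/2)$ with $\omega\le\epsilon$. Every point of the segment $[e^{-i\omega},e^{i\omega}]$ is then within $\epsilon$ of $1$.

\subsection{Networks}
A \emph{network} is a form on $\C^N$, with its usual inner product, of the type
\[
\mathfrak b(f,g)=\sum_{v\ne w}z_{vw}c_{vw}(f_v-f_w)\overline{(g_v-g_w)},
\]
where $c_{vw}\ge0$, $z_{vw}=e^{i\omega}$ for $v<w$, and $z_{vw}=e^{-i\omega}$ for $v>w$.

\begin{Lem}\label{L:network}
There are networks whose operators have arbitrarily large $\varkappa$.
\end{Lem}

\begin{proof}
By Lemma~\ref{L:matrix} and \eqref{E:split}, there are matrices $B=e^{i\omega}B_++e^{-i\omega}B_-$ with $B_\pm\ge0$ and $\varkappa(B)$ arbitrarily large. Regard $B_\pm$ as real symmetric operators on $\R^d=\C^n$, where $d=2n$, and complexify. Up to a single unitary change of basis, this replaces $B_\pm$ by $B_\pm\oplus\overline{B_\pm}$, which does not decrease $\varkappa$. We may therefore assume that
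\[
B=\sum_ez_e\beta_e\,e\otimes e,
\]
where the sum is over finitely many unit vectors $e\in\R^d$, with $\beta_e\ge0$ and $z_e=e^{\pm i\omega}$.

Let $\sigma_e$ be the reflection in $e^\perp$, acting on $L^2(S^{d-1})$ with the uniform probability measure $\mu$. Consider the bounded operator
\[
\mathcal L=\tfrac12\sum_ez_e\beta_e(I-\sigma_e).
\]
The linear functions $l_f(x)=\sqrt d\sum_if_ix_i$ satisfy $\|l_f\|=|f|$ and $\mathcal Ll_f=l_{Bf}$.

Partition the sphere into sets $Y_1,\dots,Y_N$ of equal measure and small diameter, and let $P$ be the corresponding averaging operator. If $g$ is a step function with values $g_v$, then
\[
\langle(I-\sigma_e)g,g\rangle=\tfrac12\sum_{v,w}\mu(Y_v\cap\sigma_eY_w)|g_v-g_w|^2 .
\]
So the form of $\mathcal L$, restricted to step functions, is a network, up to a constant factor in the inner product. The map $\iota f=Pl_f$ satisfies \eqref{E:quasi} when the diameters are small enough. Now apply Lemma~\ref{L:transfer}.
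\end{proof}

\subsection{Rooms and Passages}
We realise a given network by a family of \emph{blocks} depending on a large parameter $R$. A block consists of rooms $U_1,\dots,U_N$ and finitely many passages. A passage is a cylinder $(0,\ell)\times\Sigma$ on which the Dirichlet integral is that of the product metric. Its \emph{conductance} is $|\Sigma|/\ell$.

Whenever $c_{vw}>0$, a passage $P_{vw}$ of conductance $c_{vw}/R$ joins $U_v$ to $U_w$. All other passages have conductance $o(1/R)$. One of them joins $U_1$ to the rest of the ambient space, and the block has no other connection with it. As $R\to\infty$, we require the following:
\begin{enumerate}
\item[(B1)] The volumes of the rooms tend to a common limit $\mu_0>0$, and the volumes of the passages tend to $0$;
\item[(B2)] If $\Sigma$ is an end of $P_{vw}$ that lies on the room $U$, and $\varphi_\Sigma,\varphi_U$ denote mean values, then $|\varphi_\Sigma-\varphi_U|^2\le o(R)\int_U|\nabla\varphi|^2$ uniformly for $\varphi\in W^{1,2}(U)$.
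\end{enumerate}
The coefficient $a$ takes values in $[e^{-i\omega},e^{i\omega}]$ and equals $z_{vw}$ on $P_{vw}$. It is otherwise arbitrary.

\begin{Prop}\label{P:block}
Let $B$ be the operator of a network and let $0<k<\varkappa(B)$. If $R$ is large enough, then there is a nonzero $u\in W^{1,2}$, supported in the block, such that
\[
S_L(u)\ge k\sqrt{\cos\omega}\,\|\nabla u\|\quad\text{and}\quad\|u\|\le C\|\nabla u\| .
\]
Neither $R$ nor $C$ depends on the rest of the ambient space. If the block is dilated by a factor $s$, then the same holds with $sC$ in place of $C$.
\end{Prop}

\begin{proof}
Rescale the inner product to $\mu_0^{-1}\int u\bar\varphi$, and the form to $\fa(u,\varphi)=R\int a\nabla u\cdot\overline{\nabla\varphi}$. This does not change the ratio $S_L(u)/\fh(u)^{1/2}$. Let $\iota f$ equal $f_v$ on $U_v$, vanish outside the block, and be affine along each passage. Then $\|\iota f\|\to|f|$ by (B1).

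By the Cauchy--Schwarz inequality, the passages of conductance $o(1/R)$ contribute $o(1)|f|\fh(\varphi)^{1/2}$ to $\fa(\iota f,\varphi)$. The passage $P_{vw}$, with ends $\Sigma$ on $U_v$ and $\Sigma'$ on $U_w$, contributes exactly
\[
z_{vw}c_{vw}(f_v-f_w)\overline{(\varphi_\Sigma-\varphi_{\Sigma'})} .
\]
By (B2), replacing $\varphi_\Sigma$ and $\varphi_{\Sigma'}$ by $\varphi_{U_v}$ and $\varphi_{U_w}$ causes an error $o(1)|f|\fh(\varphi)^{1/2}$. Using (B1) once more, we obtain
\begin{align*}
\fa(\iota f,\varphi)&=\sum_v(Bf)_v\overline{\varphi_{U_v}}+o(1)|f|\fh(\varphi)^{1/2}\\
&=\langle\iota Bf,\varphi\rangle+o(1)|f|\big(\|\varphi\|+\fh(\varphi)^{1/2}\big).
\end{align*}
These errors are estimated within the block. Lemma~\ref{L:transfer} now gives the two inequalities, and the last assertion follows by scaling.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:fail}]
By Lemma~\ref{L:network} and Proposition~\ref{P:block}, it will suffice to construct blocks for an arbitrary network in each setting. Indeed, we can then attach a sequence of blocks to a fixed base and obtain nonzero functions $u_j$ with
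\[
S_L(u_j)\ge j\|\nabla u_j\| .
\]
By Lemma~\ref{L:Mc}, this rules out the homogeneous estimate. If the blocks are shrunk sufficiently, then also $\|u_j\|\le\|\nabla u_j\|$. In that case $W^{1,2}\not\subseteq\Dom(\sqrt L)$, since the inclusion and the closed graph theorem would give $S_L(u_j)\le C\|\nabla u_j\|$. In each construction the passages have disjoint closures and form a locally finite family, so $a$ can be chosen smooth.

\smallskip
\emph{The domain in} (1). Let $I_v=(2v-2,2v-1)$. Define $U_v$ to be the interior of the closure of
\[
\big((0,2N)\times I_v\times(0,1)\big)\cup\big(I_v\times I_v\times(1,2)\big)\cup\big(I_v\times(0,2N)\times(2,3)\big).
\]
These are Lipschitz domains of equal volume with disjoint closures. Let $P_{vw}=\Sigma\times(1,2)$, where $\Sigma$ is the square of area $c_{vw}/R$ concentric with $I_w\times I_v$. A further vertical passage, of length $1$ and cross-sectional area $R^{-2}$, descends from the bottom of $U_1$.

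Condition (B1) is clear. The trace of $W^{1,2}(U)$ lies in $L^4(\partial U)$. So H\"older's and Poincar\'e's inequalities give (B2), with $CR^{1/2}$ in place of $o(R)$.

Shrink the blocks, and stand them disjointly on the top face of the unit cube so that they accumulate at a single point. Let $\Omega$ be the union of the open cube, the rooms, the passages and the openings between them.

\smallskip
\emph{The surfaces in} (2) \emph{and} (3). A \emph{joint} of radius $r$ and length $\ell\ge3$, between two points of flat surfaces, is made as follows. Remove the discs of radius $r$ about the points, and insert the cylinder $(0,\ell)\times(\R/2\pi\Z)$ with the metric
\[
r^2\psi(s)^2(ds^2+d\vartheta^2).
\]
Here $0<\psi\le1$ is smooth and equals $e^{-\min\{s,\ell-s\}}$ near both ends, so the resulting metric is smooth. By the conformal invariance of the Dirichlet integral, the cylinder is a passage of conductance $2\pi/\ell$. Its area is at most $2\pi r^2\ell$.

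Take $2N$ copies of the flat torus $(\R/N\Z)\times(\R/\Z)$, and call them rows $1,\dots,N$ and columns $1,\dots,N$. For all $v$ and $w$, join the point $(w,0)$ of row $v$ to the point $(v,0)$ of column $w$, as follows:
\begin{itemize}
\item If $v=w$, use a fixed joint with $r=1/10$ and $\ell=3$. Row $v$, column $v$ and this joint form the room $U_v$.
\item If $v\ne w$, use $r=1/R$. Take $\ell=2\pi R/c_{vw}$ if $c_{vw}>0$, and $\ell=R^{3/2}$ otherwise.
\end{itemize}
Finally, join the point $(\frac12,0)$ of the first row to a point of the Euclidean plane, with $r=1/R$ and $\ell=R^{3/2}$.

Condition (B1) holds because the passages have area $O(R^{-1/2})$. Integration in polar coordinates shows that the means of $\varphi$ over concentric circles of radii $1/R$ and $1/10$ differ by at most $C(\log R)^{1/2}\|\nabla\varphi\|_{L^2(U)}$. The trace and Poincar\'e inequalities on $U$ are uniform in $R$, since functions extend across the small discs by inversion and a cutoff. This gives (B2), with $C\log R$ in place of $o(R)$.

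To prove (3), let $\psi$ have a fixed profile on $[0,1]$ and $[\ell-1,\ell]$, and be constant in between. Dilate each block by its own parameter $R$, and attach the blocks to the plane at widely separated points. The resulting surface is complete, and has bounded curvature and positive injectivity radius.

To prove (2), choose $\psi(s)\eqsim e^{-\min\{s,\ell-s\}}$ with absolute constants. Each joint is then uniformly bi-Lipschitz to two flat annuli glued along their inner circles. Hence balls of radius $r\le1$ in a block have area $\eqsim r^2$. At larger scales, the block is roughly isometric to the graph $(\Z/N\Z)^2$, with absolute constants. The area estimate therefore persists up to the diameter of the block, uniformly in $N$, $R$ and the $c_{vw}$.

Shrink the $j$th block to diameter at most $1$, and far enough that $\|u_j\|\le\|\nabla u_j\|$. Attach it to the plane at $(10j,0)$. The resulting surface is complete. A ball of radius $r$ meets at most $1+r$ blocks, each in a set of area at most $C\min\{r,1\}^2$. It also contains either a ball of comparable radius in one block, or a set of area comparable to $r^2$ in the base plane. Thus $V(x,r)\eqsim r^2$ for all $x$ and $r$.
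\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:H2}]
Let $M$ and $a$ be as in Theorem~\ref{T:fail}(2). Define $\mathcal D(u,F)=(d^*F,a\,du)$ for functions $u$ and $1$-forms $F$, and let $\mathcal D$ vanish on $2$-forms. This is a self-adjoint operator composed with a bounded, strictly accretive multiplication. It is therefore bisectorial (see \cite{AKMc}), which gives (H1). Its commutator with a function $\eta$ is a multiplication bounded by $|d\eta|$, which gives (H3).

On functions we have $\mathcal D^2=L$. So, for $u\in\Dom(L)$,
\[
(L+bI)^{1/2}u=\mathcal D(\mathcal D^2+bI)^{-1/2}\mathcal Du+b(L+bI)^{-1/2}u .
\]
If the local Riesz transform were bounded, then $\|(L+bI)^{1/2}u\|\le C\|u\|_{W^{1,2}}$ on $\Dom(L)$. By density, this would give $W^{1,2}\subseteq\Dom(\sqrt L)$, a contradiction. Finally, $z(z^2+b)^{-1/2}$ is bounded and holomorphic on the union of any given bisector and disc once $b$ is large. Hence (H2) fails.
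\end{proof}

\end{document}
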